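\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
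\newcommand{\sfM}{\mathsf M}
\newcommand{\sfQ}{\mathsf Q}
\newcommand{\sfV}{\mathsf V}
\newcommand{\W}{\widehat{\mathsf W}}
\newcommand{\T}{\mathrm T}
\newcommand{\rR}{\mathrm R}
\newcommand{\bL}{\mathbb L}
\newcommand{\hh}{[\![\hbar]\!]}
\newcommand{\hp}{(\!(\hbar)\!)}
\newcommand{\loc}{[\hbar^{-1}]}
\newcommand{\RcHom}{\mathbb R\mathcal Hom}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ubox}{\mathbin{\underline{\boxtimes}}}
\newcommand{\uten}{\mathbin{\underline{\otimes}}}

\begin{document}

\title{Quantization of derived Lagrangians and perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

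\begin{abstract}
Gunningham and Safronov identified the tensor product of the canonical quantizations of two oriented holomorphic Lagrangian submanifolds with the DT sheaf of their intersection. We remove the assumption that the Lagrangians are smooth and embedded. To each oriented derived Lagrangian which is proper over a holomorphic symplectic manifold we attach a canonical self-dual holonomic complex. We prove that this assignment turns composition of Lagrangian correspondences, with no transversality condition, into convolution of kernels. A derived Lagrangian in a point is a d-critical locus, and its quantization is the DT sheaf with its monodromy. Consequently the tensor product and the RHom complex of any two of these holonomic complexes are computed by the DT sheaf of the fiber product.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a holomorphic symplectic manifold of dimension $2n$ and let $\W_S$ be its canonical $\C\hp$-algebroid \cite{PS}. We start from two constructions:
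\begin{itemize}
\item A Lagrangian submanifold $L\subset S$ with a square root of $K_L$ supports a canonical simple holonomic $\W_S$-module $\sfM_L$ \cite{DS}.
\item An oriented d-critical locus $X$ supports the DT sheaf $\phi_X$, a perverse sheaf with a monodromy automorphism $T_X$ \cite{BBDJS}. We write $\RH^{-1}(\phi_X,T_X)$ for $\phi_X\otimes\C\hp$ with the regular $\hbar$-connection of monodromy $T_X$.
\end{itemize}
Gunningham and Safronov \cite[Theorem 7.1]{GS} proved that the derived tensor product of the modules of two submanifolds $L,M$ is $\RH^{-1}(\phi_{L\cap M},T_{L\cap M})$.

In derived symplectic geometry \cite{PTVV} both constructions take a Lagrangian as input, in $S$ and in a point respectively, and $L\cap M$ is a composite of correspondences $\pt\to S\to\pt$. The aim of this paper is to extend the comparison to derived Lagrangians and to arbitrary composites.

We use a classical model for derived Lagrangians, in the spirit of Joyce's d-critical loci, which we call \emph{d-Lagrangians} (Definition \ref{def:dLag}). Locally such a map $i\colon L\to S$ has the form
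\[
\{(x,y)\mid \partial_yf=0\}\longrightarrow \T^*\C^n,\qquad (x,y)\mapsto(x,\partial_xf),
\]
where $f(x,y)$ is any holomorphic function. Thus $L$ may be singular, non-reduced and of dimension larger than $n$. It has a virtual canonical bundle, and an orientation is a square root of this bundle. The same map defines a d-Lagrangian $\overline L$ in the opposite manifold $\overline S$. Oriented d-Lagrangian correspondences can always be composed, by $L\circ M=L\times_{S_2}M$.

\begin{maintheorem}\label{main:quant}
Every oriented d-Lagrangian $i\colon L\to S$ carries a canonical complex $\sfM_L$ of $i^{-1}\W_S$-modules. When $i$ is proper, put $\sfQ(L)=\rR i_*\sfM_L$. These complexes have the following properties.
\begin{enumerate}
\item If $L$ is a Lagrangian submanifold, then $\sfM_L$ is the module of \cite{DS}.
\item If $S$ is a point, then $\sfM_L$ has a natural $\hbar$-connection and $\sfM_L\cong\RH^{-1}(\phi_L,T_L)$.
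\item If $i$ is proper, then $\sfQ(L)$ is a bounded complex with holonomic cohomology and
\[\RcHom_{\W_S}(\sfQ(L),\W_S)[n]\cong\sfQ(\overline L).\]
\item Let $L\to S_1\times\overline S_2$ and $M\to S_2\times\overline S_3$ be proper oriented d-Lagrangians, and let $k\colon L\circ M\to S_1\times S_2\times S_3$ be the natural map. Then
\[\sfQ(L)\uten^\bL_{\W_{S_2}}\sfQ(M)\cong\rR k_*\sfM_{L\circ M}.\]
In particular, if $L\circ M$ is proper over $S_1\times S_3$, then $\sfQ(L)\circ\sfQ(M)\cong\sfQ(L\circ M)$.
\end{enumerate}
\end{maintheorem}

Here $\uten^\bL$ and $\circ$ are the tensor product and the convolution of kernels from \cite[Section 3.1]{KS}. Taking $S_1=S_3=\pt$ gives the extension of the Gunningham--Safronov theorem.

\begin{maintheorem}\label{main:comparison}
Let $L,M\to S$ be proper oriented d-Lagrangians. Then $X=L\times_SM$ is an oriented d-critical locus. If $\pi\colon X\to S$ is the projection, there are isomorphisms
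\begin{align*}
\sfQ(\overline L)\otimes^\bL_{\W_S}\sfQ(M)&\cong\rR\pi_*\RH^{-1}(\phi_X,T_X),\\
\RcHom_{\W_S}(\sfQ(L),\sfQ(M))[n]&\cong\rR\pi_*\phi_X\otimes_\C\C\hp.
\end{align*}
Near every point of $S$ the first one intertwines the $\hbar$-connections.
\end{maintheorem}

We make no algebraicity, exactness or K\"ahler assumption on $S$ or on the Lagrangians.

\subsection*{A category of derived Lagrangians}
By Theorem \ref{main:comparison} the complexes $\sfQ(L)$ span a dg category of holonomic $\W_S$-modules in which
\[\operatorname{Ext}^j(\sfQ(L),\sfQ(M))\cong\mathrm H^{j-n}(L\times_SM,\phi_{L\times_SM}\otimes\C\hp).\]
So over $\C\hp$ the Fukaya-like category proposed in \cite[Remark 6.15]{BBDJS}, constructed for submanifolds in \cite{GS} and studied in \cite{Mladenov}, extends to all proper oriented d-Lagrangians. Compact correspondences act on it by convolution. Its composition law is the Yoneda product. We do not compare this product with the one given by the Lagrangian classes of \cite[Conjecture 1.1]{JS}, and we do not prove that $\sfQ(L)$ is regular.

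\subsection*{Earlier work}
The existence of some quantization of a derived Lagrangian is not new. Pridham \cite{Pridham} constructs self-dual quantizations of oriented derived Lagrangians, even in stacks, depending on a formality isomorphism and a cohomological parameter. He assembles them into a dg category, proves a functoriality statement for correspondences, and relates the Hom complexes to vanishing cycles. The additions made here are a canonical object over $\W_S$, the holonomicity and self-duality of its direct image, the formula for the convolution of these direct images, and the global identification with the DT sheaf and its monodromy.

For smooth Lagrangians, \cite[Theorem C]{GS2} is an algebraic counterpart of the theorem of \cite{GS}. For exact Lagrangians in a cotangent bundle, the algebraic counterpart of our classical model is the notion of a relative d-critical structure in \cite{KKPS}. Composition of microsheaf quantizations in real exact symplectic geometry is studied in \cite{LNS}.

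\subsection*{Charts and Hamiltonian flows}
We write $L$ locally as the intersection of $S\times P$ with a smooth Lagrangian $\Lambda\subset S\times\overline{\T^*P}$. The simple module on $\Lambda$ induces a coherent $\cD_P\hh$-module, and $\sfM_L$ is the Spencer complex of this module with $\hbar$ inverted. Gluing can therefore be done in an abelian category.

Two choices of $\Lambda$ are related by the flow of a Hamiltonian $H$ vanishing to second order on $P$. This is a variant of the equivalence of phase functions \cite{Hormander} and of critical charts \cite{Joyce}. The operator $\exp(\widehat H/\hbar)$ converges in $\cD_P\hh$ and provides the transition map. The main point is that this map does not depend on $H$ (Proposition \ref{prop:gluing}), which plays the role of the theorem on symmetries of vanishing cycles in \cite{BBDJS}. Finally we replace $L$ by a Stein tube in $L\times\C^N$, following Grauert \cite{Grauert}, and obtain finiteness, duality and a K\"unneth formula from the theory of elliptic pairs \cite{SS}.

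The passage from DQ modules to $\cD_P\hh$-modules comes from \cite[Chapter 7]{KS}. The use of the $\hbar$-connection to remove scalar ambiguities comes from \cite{PS,DS,GS}. We also use the local comparison of \cite[Section 5]{GS}, which builds on \cite{SabbahSaito}, but not the gluing argument of \cite[Section 7]{GS}.

\subsection*{Conventions}
\begin{itemize}
\item Complex spaces are Hausdorff, second countable and of bounded embedding dimension. An immersion is a map which is an embedding locally on the source.
\item We write $(p,\eta)$ for cotangent coordinates on $\T^*P$ and identify $P$ with the zero section. We put $\cD_P^\hbar=\cD_P\hh$. For a right $\cD_P$-module $\cN$, its Spencer complex $\Sp(\cN)=\cN\otimes\wedge^{-\bullet}\T_P$ represents $\cN\otimes^\bL_{\cD_P}\cO_P$.
\item Torsion means $\hbar$-torsion, and complete means cohomologically complete. Completeness is a local property. It holds for coherent complexes and is preserved by derived direct images. A map of complete complexes is an isomorphism if its derived reduction modulo $\hbar$ is one. A bounded complete complex is coherent if its reduction is. For these facts, and for the Noetherian property of the $\hbar$-adic sheaves of rings used below, see \cite[Chapter 1]{KS}.
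\end{itemize}

\section{Derived Lagrangians}

This section introduces d-Lagrangians, their orientations and their composition. We use two facts from linear symplectic algebra. Let $\Lambda\subset S\times\overline{S'}$ and $Z\subset S'$ be Lagrangian submanifolds. First, $\Lambda\to S$ is a submersion exactly when $\Lambda\to S'$ is an immersion. Second, $\Lambda\to S'$ is transverse to $Z$ exactly when $\Lambda\times_{S'}Z\to S$ is injective on Zariski tangent spaces, and this map is then a Lagrangian immersion.

\subsection{Charts}
Let $i\colon L\to(S,\omega)$ be a map from a complex space. Locally it factors as a closed embedding $L\subset C$, with ideal $I$, followed by a submersion $q\colon C\to S$. Consider the sheaf of sets
\[\{\beta\in I\Omega^1_C\mid d\beta=q^*\omega\}/d(I^2)\]
on $L$. It does not depend on $C$. Indeed, locally $C\cong S\times\C^m$, so any two factorizations are related by maps over $S$ which restrict to the identity of $L$. Two such maps are joined by a linear homotopy, whose velocity $v$ is vertical and vanishes on $L$. By Cartan's formula the two pullbacks of $\beta$ differ by $d\int\iota_v\beta$, and $\int\iota_v\beta\in I^2$. A global section of this sheaf is an \defterm{isotropic structure} on $i$.

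Let $e\colon L\to P$ be an immersion into a manifold, defined near $l\in L$. A \defterm{chart over $e$} is a germ of a Lagrangian submanifold $\Lambda\subset S\times\overline{\T^*P}$ such that $(i,e)$ identifies $L$ near $l$ with the analytic space $\Lambda\cap(S\times P)$. A tangent vector to $\Lambda$ at $l$ killed by $d\eta$ is tangent to $L$. Hence $\Lambda\to\T^*P$ is an immersion and $\Lambda\to S$ is a submersion. So $\beta=\eta\,dp|_\Lambda$ defines an isotropic structure.

\begin{defn}\label{def:dLag}
A \defterm{d-Lagrangian} in $S$ is a map $i\colon L\to S$ with an isotropic structure which is locally induced by a chart. From now on, charts of a d-Lagrangian are required to induce its isotropic structure.
\end{defn}

\begin{example}
For a function $f(x,y)$ on an open subset $P\subset\C^n\times\C^r$, the covectors $\xi\,dx-df$ form a Lagrangian in $\T^*\C^n\times\overline{\T^*P}$ with coordinates $(x,y,\xi)$. It is a chart for $L=\{\partial_yf=0\}$.

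In particular a Lagrangian submanifold is a d-Lagrangian. Its isotropic structure is unique, since for smooth $L$ every closed form in $I\Omega^1_C$ lies in $d(I^2)$.
\end{example}

\begin{lm}\label{lm:existence}
A d-Lagrangian has charts over every locally defined immersion.
\end{lm}
\begin{proof}
Let $\Lambda$ be a chart over $e$ and let $e'\colon L\to P'$ be another immersion. Locally $e'=h\circ e$ for some $h\colon P\to P'$. Compose $\Lambda$ with the correspondence $\{p'=h(p),\ \eta=dh^*\eta'\}$. A tangent vector to the resulting space $\Lambda'$ which is killed by $d\eta'$ is tangent to $L$, so it vanishes if it is also killed by $dp'$. Thus $\Lambda'$ is a smooth Lagrangian germ, and $\Lambda'\cap\{\eta'=0\}=L$. The map $\Lambda'\to\Lambda$ lies over $S$ and pulls $\eta\,dp$ back to $\eta'dp'$.
\end{proof}

\subsection{Change of charts}

\begin{prop}\label{prop:flows}
Let $\Lambda_0,\Lambda_1$ be charts at $l$ over the same immersion $e$. Then $\Lambda_0$ is carried to $\Lambda_1$ by a finite composite of flows of time-dependent holomorphic Hamiltonians on $\T^*P$ of the form
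\begin{equation}\label{eq:H}
H_u=\sum a_{jk,u}(p,\eta)\,\eta_j\eta_k.
\end{equation}
If some of the coordinates $p_j$ already define an immersion of $L$, the Hamiltonians can be chosen independent of the remaining $p_j$.
\end{prop}
\begin{proof}
\textbf{Step 1}. The image of $\T_lL$ in $\T_{i(l)}S$ is a Lagrangian subspace, being a linear symplectic reduction of $\T_l\Lambda_0$. Choose Darboux coordinates $(x,\xi)$ on $S$ such that $dx$ gives coordinates on this image. Let $E\subset\T_lL$ be the kernel of $di$. Split $p=(y,z)$ and $\eta=(\theta,\zeta)$ so that $dy$ gives coordinates on $E$. Then $(dx,dy)$ is a basis of $\T_l^*L$.

On any chart $\Lambda$ over $e$ the functions $(x,y,\zeta)$ are coordinates. Indeed, a tangent vector killed by $dx,dy,d\zeta$ is symplectically orthogonal to $E$, so it is killed by $d\theta$. It then lies in $\T_lL$ and must vanish. Hence there is a function $F(x,y,\zeta)$ with
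\begin{equation}\label{eq:normalform}
\Lambda=\{\xi=\partial_xF,\ \theta=-\partial_yF,\ z=\partial_\zeta F\},\qquad\beta=\xi\,dx-d(F-z\zeta).
\end{equation}
In these coordinates $L$ is embedded by $(x,y,0)$. So its ideal $I=(\zeta,\partial_yF)$ is independent of the chart, and $I\subset(\zeta)+\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal.

\textbf{Step 2}. Let $F_0,F_1$ describe $\Lambda_0,\Lambda_1$ and vanish at $l$. Choose a map $\varphi\colon\Lambda_0\to\Lambda_1$ over $S$ which is the identity on $L$. It has the form $(x,y+y',\zeta+\zeta')$ with $y',\zeta'\in I$. Modulo $I^2$ we have
\[\varphi^*F_1\equiv F_1+z\zeta',\qquad\varphi^*(z\zeta)\equiv z\zeta+z\zeta'.\]
The two charts induce the same isotropic structure, so \eqref{eq:normalform} gives $\psi=F_1-F_0\in I^2$.

\textbf{Step 3}. Define $\Lambda_u$ by \eqref{eq:normalform} with $F_u=F_0+u\psi$ for $u\in[0,1]$. We have $d\psi\in I\Omega^1$. Since $\partial_yI\subset\mathfrak m$, we also have $\partial_y\psi\in\mathfrak mI$. By Nakayama's lemma $(\zeta,\partial_yF_u)=I$, and this holds with $u$ as a holomorphic parameter. So every $\Lambda_u$ meets $S\times P$ in $L$. Locally in $u$ we can then write $\psi=\sum a_{jk,u}\eta_j\eta_k$ on $\Lambda_u$.

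The functions $\eta$, together with any set of coordinates $p_j$ which immerse $L$, immerse $\Lambda_u$. We may therefore extend the $a_{jk,u}$ to functions of these variables. Now $\partial_uF_u=H_u|_{\Lambda_u}$. This is the Hamilton--Jacobi equation, which says that the flow of $H_u$, taken with the appropriate sign, transports the family $\Lambda_u$. The flow fixes $l$, so it is defined near $l$. A subdivision of $[0,1]$ finishes the proof.
\end{proof}

\begin{remark}\label{rem:dcrit}
Since $F-\zeta\partial_\zeta F\equiv F(x,y,0)$ modulo $(\zeta)^2$, formula \eqref{eq:normalform} shows that every d-Lagrangian is locally given by the generating function $f=F(x,y,0)$. For $S=\pt$ write $\beta=-df$ with $f|_{L^\red}=0$. Isotropic structures then become sections of Joyce's sheaf $\mathcal S^0_L$ \cite{Joyce}. So d-Lagrangians in a point are exactly d-critical loci.
\end{remark}

\subsection{Orientations and composition}\label{sect:orientation}
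From now on \emph{all auxiliary manifolds $P,P',\dots$ have even dimension}. This removes the signs from the residue maps below.

For a chart $\Lambda$ over $e$ put $K_e=(K_\Lambda\otimes K_P)|_{L^\red}$. The flows of \eqref{eq:H} fix $P$ pointwise and act trivially on its normal bundle. So a composite of them has unipotent differential along $S\times P$. If it preserves $\Lambda$, it acts trivially on $K_e$. By Proposition \ref{prop:flows} the line bundle $K_e$ is independent of $\Lambda$.

Let $e'\colon L\to P'$ be any holomorphic map and let $\Lambda$ be a chart over $(e,e')$. As in Lemma \ref{lm:existence}, the intersection
\[\Lambda^\flat=\Lambda\cap\{\eta'=0\}\]
is transverse and gives a chart over $e$. Its normal bundle has determinant $K_{P'}$, so the residue gives $K_{(e,e')}\cong K_e$. This map is independent of $\Lambda$. Indeed, two charts are related by Hamiltonians $H$ independent of $p'$. Their flows preserve $\eta'$ and induce the flows of $H|_{\eta'=0}$ on $\T^*P$. The residue maps are transitive.

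\begin{remark}\label{rem:principle}
Suppose objects $E_e$ are given with transitive isomorphisms $E_{(e,e')}\to E_e$, natural under isomorphisms of the auxiliary manifolds. For two immersions we get an isomorphism $E_e\leftarrow E_{(e,e')}\to E_{e'}$. Triple products show that these isomorphisms satisfy the cocycle condition. In particular we get the identity for $e=e'$, and it follows that we recover the given isomorphism for $e'=(e,e'')$.
\end{remark}

Thus the $K_e$ glue to the \defterm{virtual canonical bundle} $K_L^\vir$ on $L^\red$. An \defterm{orientation} is a square root of it. For a Lagrangian submanifold every chart is transverse to $S\times P$, and the residue gives $K_L^\vir=K_L$. Replacing $\eta$ by $-\eta$ in all charts defines $\overline L\to\overline S$, with the same orientations.

Let $L\to S_1\times\overline S_2$ and $M\to S_2\times\overline S_3$ be d-Lagrangians. Adding the forms $\beta$ gives an isotropic structure on
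\[L\circ M=L\times_{S_2}M\longrightarrow S_1\times\overline S_3.\]
Take charts $\Lambda_1,\Lambda_2$ over immersions into $P_1,P_2$. They are submersive over $S_2$, so $\Lambda_1\circ\Lambda_2=\Lambda_1\times_{S_2}\Lambda_2$ is a chart for $L\circ M$ over its immersion into $P_1\times P_2$. Dividing by the Liouville volume form of $S_2$ identifies $K_{\Lambda_1}\otimes K_{\Lambda_2}$ with $K_{\Lambda_1\circ\Lambda_2}$. This commutes with flows and residues. So $L\circ M$ is a d-Lagrangian, and orientations of $L$ and $M$ orient it. The case $S_2=\pt$ defines products.

\section{DQ modules}

In this section we collect the properties of simple modules that we need, in a form which determines them up to a unique isomorphism.

\subsection{The canonical algebroid}
In Darboux coordinates $(x,\xi)$ let $\cA=\cO\hh$ be the algebra of formal WKB operators of order at most zero on half-forms, with $\widehat\xi=\hbar\partial_x$. Let $\cA[t]$ be obtained by adjoining $t=\hbar^2\partial_\hbar$, which commutes with $x$ and $\partial_x$. Note that $[t,\cA]\subset\hbar\cA$. There is an antiinvolution $*$ which fixes $x,\widehat\xi,t$ and sends $\hbar$ to $-\hbar$.

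A \defterm{quantized symplectic transformation} (QST) is a $\C\hh$-linear isomorphism of two such algebras covering a symplectomorphism, together with an extension $t\mapsto t+r$, $r\in\cA$, which commutes with $*$.

A QST covering the identity is conjugation by a unique $a\in1+\hbar\cA$, followed by a translation $t\mapsto t+c$ with $c\in\C$. To see this, recall that on $\cA$ it is locally conjugation by a unit $a$. As $a^*a$ is central, we may take $a\equiv1$ modulo $\hbar$. The remaining change of $t$ is central, so it lies in $\C\hh$, and its linear term vanishes by compatibility with $*$. Multiplying $a$ by $v\in1+\hbar\C\hh$ changes it by $\hbar^2v'/v$. A unique $v$ removes the higher terms.

The algebroid $\cA_S$ of \cite{PS} is glued from the algebras $\cA$ using QSTs and these elements $a$; see also \cite[Section 4]{GS}. We have $\W_S=\cA_S\loc$. By the uniqueness just shown, any QST can serve as a change of chart. It follows that $\cA_{\overline S}=\cA_S^{\mathrm{op}}$ by transposition, and that $\cA_{S\times S'}$ is the completed external product $\cA_S\ubox\cA_{S'}$. It also follows that an action of $t$ on an $\cA_S$-module makes sense locally, up to an additive constant. On right modules we use the rule $t(ma)=t(m)a+m[t,a]$. On tensor products $t$ acts by the Leibniz rule. The \defterm{$\hbar$-connection} is $\hbar^{-1}t$.

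\subsection{Normalized modules}

\begin{defn}
Let $\Lambda\subset S$ be an oriented Lagrangian submanifold and $\nu\in\C$. A \defterm{normalized module of order $\nu$} along $\Lambda$ is a torsion-free coherent $\cA_S$-module $\sfV$ with a \defterm{symbol} isomorphism $\sfV/\hbar\cong K_\Lambda^{1/2}$ and an action of $t$, given locally up to a constant, subject to the following condition. If $b=ct+a$, with $c\in\C$ and $a\in\cA$, satisfies $b^*=b$ and $b\sfV\subset\hbar\sfV$, then $\hbar^{-1}b-c\nu$ acts on $K_\Lambda^{1/2}$ as the Lie derivative along a vector field.
\end{defn}

The condition is invariant under QSTs. It is also unaffected if the isomorphism $(K_\Lambda^{1/2})^{\otimes2}\cong K_\Lambda$ is multiplied by a constant.

\begin{prop}\label{prop:normalized}
Normalized modules have the following properties.
\begin{enumerate}
\item A normalized module $\sfV_\Lambda$ of order $\nu$ exists and is unique up to a unique isomorphism. If $\Lambda$ is the graph of $df$, it is $\cO\hh e^{f/\hbar}\sqrt{dx}$, and $t$ acts on coefficients by $\hbar^2\partial_\hbar-f+\nu\hbar$.
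\item External products of normalized modules are normalized, and the orders add.
\item Let $\Lambda\subset S\times\overline{S'}$ be transverse to $Z\subset S'$. Then $\sfV_\Lambda\otimes^\bL_{\cA_{S'}}\sfV_Z$ is a normalized module along the immersed Lagrangian $\Lambda\times_{S'}Z$, of order $\nu_\Lambda+\nu_Z+\frac12\dim Z$.
\item The complex $\RcHom_{\cA_S}(\sfV_\Lambda,\cA_S)[\dim\Lambda]$ is a normalized module along $\overline\Lambda$, of order $-\nu-\dim\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By a QST we may assume that $\Lambda$ is the zero section. A self-adjoint element whose symbol vanishes on $\Lambda$ equals $\frac12\sum(a_j\widehat\xi_j+\widehat\xi_ja_j)$ modulo $\hbar^2$, with $a_j^*=a_j$. So the stated module is normalized.

Any simple module along $\Lambda$ is locally isomorphic to $\cO\hh$ \cite[Lemma 6.2.1]{KS}, whose endomorphisms are $\C\hh$. The condition for $b=\widehat\xi_j$ shows that the symbol of $1$ is a constant multiple of $\sqrt{dx}$, and we rescale to make the constant one. Next, $t-\hbar^2\partial_\hbar$ is an endomorphism $c_0+c_1\hbar+\cdots$, and the condition for $b=t-c_0$ gives $c_1=\nu$. A unique automorphism in $1+\hbar\C\hh$ removes the higher terms. This proves local uniqueness, so the local models glue.

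(2) This is clear from the local models.

(3) Choose Darboux coordinates $(y,\theta)$ on $S'$ with $Z=\{y=0\}$. Choose $(x,\xi)$ on $S$ so that $x$ gives coordinates on $\Lambda\times_{S'}Z$. Then $\Lambda$ is the graph of $df$ for a function $f(x,y)$, and $\sfV_Z=\cA/\cA y$. The generator of $\sfV_Z$ has symbol $\sqrt{d\theta}$, so $\hbar^{-1}t$ acts on it by $\nu_Z+\frac12\dim Z$. The tensor product is the Koszul complex of the regular sequence $y$. It resolves $\cO\hh e^{f(x,0)/\hbar}$, with the asserted symbol and order.

(4) The Koszul resolution of $\cA/\cA\widehat\xi$ gives $\cA/\widehat\xi\cA$, with symbol in $K_\Lambda^{-1/2}\otimes\det\mathrm N_\Lambda=K_\Lambda^{1/2}$. The order follows from $[t,\widehat\xi_j]=\hbar\widehat\xi_j$.
\end{proof}

We refer to the uniqueness in (1) as \defterm{rigidity}. Changing $\nu$ adds a multiple of $\hbar$ to $t$ and leaves the module unchanged. The canonical module of \cite{DS} is the $\W_S$-module underlying a simple microdifferential module with symbol $K_\Lambda^{1/2}$ on the contactification. It has the local form in (1), with gluing maps which preserve $t$ and the symbol; see \cite[Sections 7.1 and 7.3]{GS}. So it equals $\sfV_\Lambda\loc$.

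\begin{example}\label{ex:diagonal}
The diagonal bimodule $\cC_S=\cA_S$ is normalized of order $-n/2$, the symbol of $1$ being the square root of the Liouville volume form. Indeed, Hamiltonian vector fields preserve this form. Also $\hbar^{-1}[t,-]$ reduces to $\xi\partial_\xi$, for which the form has weight $n$.
\end{example}

\subsection{Quantized Hamiltonian flows}
Let $\cB$ be the sheaf of formal WKB operators of order at most zero acting on functions on $P$, restricted to the zero section. Taylor expansion in $\widehat\eta=\hbar\partial_p$ embeds $\cB$ in $\cD_P^\hbar$. Let $\cJ\subset\cB$ be the ideal generated by $\hbar$ and the $\widehat\eta_j$. Then $\cJ^k=\cB\cap\hbar^k\cD_P^\hbar$. The $\cJ$-adic completion of a stalk of $\cB$ is
\[\widehat\cB=\Big\{\sum\hbar^mD_m\ \Big|\ \ord D_m\le m\Big\},\]
where the $D_m$ are germs of differential operators.

\begin{lm}\label{lm:flat}
The ring $\cD_P^\hbar\loc$ is flat over $\cB$.
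\end{lm}
\begin{proof}
We work with stalks. As in \cite[Section 7.1]{KS}, let $\cB'\subset\cB\loc$ be generated by $\cB$ and the $\partial_{p_j}$. Since $[\partial_{p_j},\cB]\subset\cB$, it is a quotient of an iterated Ore extension of $\cB$, so it is Noetherian. Since $\cB\subset\cO_P+\hbar\cB'$, we have $\cB'/\hbar=\cD_P$. Hence $\cB'$ and $\cD_P^\hbar$ have the same $\hbar$-adic completion. This completion is flat over $\cB'$. It is faithfully flat over $\cD_P^\hbar$, whose Jacobson radical contains $\hbar$. So $\cD_P^\hbar$ is flat over $\cB'$, and $\cB'\loc=\cB\loc$.
\end{proof}

Fix a point of $P$. For a holomorphic family of self-adjoint germs $\widehat H_u\in\cJ^2$, the equation
\[\partial_ug_u=g_u\,\hbar^{-1}\widehat H_u,\qquad g_0=1\]
has a unique solution in $1+\hbar\cD_P^\hbar$, because $\hbar^{-1}\widehat H_u\in\hbar\cD_P^\hbar$. Let $G$ be the group generated by all such germs $g_u$. Each Hamiltonian \eqref{eq:H} has a lift of this kind, namely $\sum\widehat\eta_j\widehat a_{jk,u}\widehat\eta_k$ with $\widehat a_{jk,u}$ symmetric and self-adjoint.

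\begin{lm}\label{lm:G}
Let $g\in G$.
\begin{enumerate}
\item The map $\Phi_g(b)=g^{-1}bg$ is the restriction to $P$ of a local QST of $\T^*P$. It covers the corresponding composite $\chi_g$ of Hamiltonian flows, and $\Phi_g(t)=t+r$ with $r=g^{-1}[t,g]\in\cJ^2$.
\item We have $g=\exp A$ for a series $A=\sum_{m\ge1}\hbar^mD_m$ with $\ord D_m\le m+1$. In particular $\hbar A\in\widehat\cB$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) This is Egorov's theorem. The equation $\partial_ub_u=[b_u,\hbar^{-1}\widehat H_u]$ is a recursive system of transport equations along the flow. So is the equation for $r_u$ obtained by putting $b_u=t+r_u$, whose inhomogeneous term $[t,\hbar^{-1}\widehat H_u]$ has no pole in $\hbar$. These systems can be solved on a fixed neighborhood of the chosen point. By uniqueness, the solution is multiplicative, commutes with $*$, and agrees on $P$ with conjugation by $g_u$. Finally $r\in\cB\cap\hbar^2\cD_P^\hbar$.

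(2) Such series form a pronilpotent Lie algebra which contains $\hbar^{-1}\cJ^2$. The claim follows from the Magnus and Baker--Campbell--Hausdorff formulas.
\end{proof}

\section{Quantization of d-Lagrangians}

In this section we construct $\sfM_L$ for an oriented d-Lagrangian $i\colon L\to S$.

\subsection{Local models}
Let $\Lambda$ be a chart over an immersion $e\colon L\to P$ and put $d=\dim P$. The orientation extends uniquely to a square root of $K_\Lambda\otimes K_P$ near $L$. Take the normalized module along $\Lambda$ of order
\[\nu=-\frac n4-\frac d2\]
and pass from half-forms on $P$ to functions. This multiplies the symbol by $K_P^{1/2}$, so the result depends only on the given square root. Its restriction to $L$ is an $(\cA_S,\cB)$-bimodule, again denoted by $\sfV_\Lambda$. It is coherent over $\cB$ because $\Lambda\to\T^*P$ is an immersion. Define
\[\cN'_\Lambda=\sfV_\Lambda\otimes_\cB\cD_P^\hbar,\qquad\cN_\Lambda=\cN'_\Lambda/\text{torsion}.\]
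These are coherent right $\cD_P^\hbar$-modules supported on $L$, with a commuting action of $\cA_S$ and a local action of $t$. By Lemma \ref{lm:flat},
\begin{equation}\label{eq:local}
\cN_\Lambda\loc\cong\sfV_\Lambda\otimes^\bL_\cB\cD_P^\hbar\loc,\qquad
\Sp(\cN_\Lambda)\loc\cong\sfV_\Lambda\otimes^\bL_\cB\cO_P\hp.
\end{equation}

\subsection{Gluing}
Let $\Lambda_0,\Lambda_1$ be two charts over $e$ at $l$. By Proposition \ref{prop:flows} there is $g\in G$ with $\chi_g(\Lambda_0)=\Lambda_1$. By Lemma \ref{lm:G} and rigidity there is a unique $\cA_S$-linear isomorphism $\gamma\colon\sfV_{\Lambda_0}\to\sfV_{\Lambda_1}$ which is the identity on the orientation over $L^\red$ and satisfies
\[\gamma(mb)=\gamma(m)\Phi_g(b),\qquad\gamma(tm)=t\gamma(m)-\gamma(m)r.\]
Here the additive constants in the two operators $t$ are chosen to match. Define
\[\Psi_g\colon\cN_{\Lambda_0}\longrightarrow\cN_{\Lambda_1},\qquad m\otimes D\mapsto\gamma(m)\otimes g^{-1}D.\]
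The formulas above show that $\Psi_g$ is an isomorphism of bimodules which commutes with $t$. Also $\Psi_{gg'}=\Psi_{g'}\Psi_g$.

\begin{prop}\label{prop:gluing}
The germ of $\Psi_g$ depends only on $\Lambda_0$ and $\Lambda_1$.
\end{prop}
\begin{proof}
It is enough to show that $\Psi_g=\id$ when $\Lambda_0=\Lambda_1=\Lambda$. Write $\sfV$ and $\cN$ for the stalks at $l$. We may assume $\cN\ne0$. Put
\[\widehat\sfV=\varprojlim\sfV/\sfV\cJ^k,\qquad\widehat\cN=\varprojlim\cN/\hbar^k.\]
The module $\widehat\cN$ is torsion-free, and it contains $\cN$ by Krull's theorem. The map $m\mapsto m\otimes1$ extends to a continuous $\widehat\cB$-linear map $\iota\colon\widehat\sfV\to\widehat\cN$. By Nakayama's lemma its image is not contained in $\hbar\widehat\cN$.

\textbf{Step 1}. We show that every bimodule endomorphism of $\widehat\sfV$ lies in $\C\hh$. Use the coordinates of \eqref{eq:normalform}, centered at $l$, and a partial Fourier transform in $z$. Then $\sfV=\cO_\Lambda\hh$. The elements $x,y,\widehat\zeta$ act by multiplication, and their conjugates act by the operators $\pm(\hbar\partial+\partial F)$.

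Give $I$ weight one and $\hbar$ weight two. Every $\widehat\eta_j$ raises the weight, so $\sfV\cJ^{2k}\subset(I,\hbar)^k$. Conversely, $\sfV/\sfV\cJ^k$ has a finite filtration whose quotients are germs of coherent $\cO$-modules supported on $L$. So it is killed by a power of $(I,\hbar)$. Thus $\widehat\sfV$ is the $(I,\hbar)$-adic completion of $\cO_\Lambda\hh$. This is a Noetherian local subring of $\C[\![x,y,\zeta,\hbar]\!]$ with maximal ideal $(x,y,\zeta,\hbar)$.

An endomorphism $E$ commutes with $x,y,\zeta,\hbar$. So $E(m)-E(1)m$ lies in every power of the maximal ideal, and it vanishes. Since $E$ also commutes with the operators $\hbar\partial$, we get $E(1)\in\C\hh$.

\textbf{Step 2}. We take the logarithm of $\gamma$. On the invertible $\cO_L$-module $\sfV/\sfV\cJ$, the map $\gamma$ is multiplication by a function equal to one on $L^\red$. So $(\gamma-1)^a\sfV\subset\sfV\cJ$ for some $a$. As $(\Phi_g-1)\cJ^k\subset\cJ^{k+1}$, it follows that $(\gamma-1)^a(\sfV\cJ^k)\subset\sfV\cJ^{k+1}$ for all $k$. Hence $\delta=\log\gamma$ is a well-defined, topologically nilpotent, $\cA_S$-linear operator on $\widehat\sfV$.

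Write $g=\exp A$ as in Lemma \ref{lm:G}. Modulo each $\sfV\cJ^k$, both sides of $\gamma^j(mb)=\gamma^j(m)\Phi_g^j(b)$ are polynomial in $j$. Comparing the linear terms gives
\[\delta(mb)=\delta(m)b+m[b,A].\]
Therefore $m\mapsto\hbar\delta(m)-m\cdot(\hbar A)$ is a bimodule endomorphism. By Step 1 it is a scalar $c\in\C\hh$.

\textbf{Step 3}. Applying $\iota$ gives $\hbar\iota(\delta m)=\hbar\iota(m)A+c\,\iota(m)$. Reducing modulo $\hbar$ shows that $c=\hbar c'$. Hence $\iota(\delta^jm)=\iota(m)(A+c')^j$ for all $j$. The left side tends to zero and $A$ is divisible by $\hbar$, so $c'\in\hbar\C\hh$. Summing the exponential series gives
\[\iota(\gamma m)=e^{c'}\iota(m)g.\]
Thus $\Psi_g$ is multiplication by $e^{c'}$. It commutes with $t$, so $c'$ is constant, and hence $c'=0$.
\end{proof}

So for any immersion $e$ of an open subset of $L$, the modules $\cN_\Lambda$ glue to an $(i^{-1}\cA_S,e^{-1}\cD_P^\hbar)$-bimodule $\cN_e$.

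\begin{remark}\label{rem:t}
The constant in $t$ can be fixed near each fiber of $i$. In a Darboux chart, $t$ acts on $\sfV_\Lambda/\hbar$ by $-f$, where $df=\xi\,dx-\beta$. Since $r\in\cJ^2$, the maps $\Psi_g$ match the operators $t$ which have the same $f|_{L^\red}$. This function is locally constant on the fibers of $i$. Near $i^{-1}(s)$ we normalize $t$ by requiring $f$ to vanish at the points of $i^{-1}(s)$.
\end{remark}

\subsection{Products and projections}

\begin{prop}\label{prop:product}
Let $e_1,e_2$ be immersions of two oriented d-Lagrangians. Then
\[\cN_{e_1\times e_2}\cong(\cN_{e_1}\boxtimes\cN_{e_2})\otimes^\bL_{\cD_{P_1}^\hbar\boxtimes\cD_{P_2}^\hbar}\cD^\hbar_{P_1\times P_2},\]
where $\boxtimes$ is taken over $\C\hh$.
\end{prop}
\begin{proof}
The right side is a coherent complex. Its reduction is the external product of the $\cD$-modules $\cN_{e_j}/\hbar$, which lies in degree zero. By Nakayama's lemma it is a torsion-free module. In a product chart, Proposition \ref{prop:normalized}(2) identifies $\cN'_{\Lambda_1\times\Lambda_2}$ with the analogous underived product of the $\cN'_{\Lambda_j}$. This module surjects onto the right side with torsion kernel. The resulting isomorphism commutes with the maps $\Psi_g$ of the two factors.
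\end{proof}

For even $N$ regard $\C^N$ as a d-Lagrangian in a point, with the zero section as a chart and $K_{\C^N}$ as its orientation. Here $\cN'$ is the quotient of $\cD^\hbar$ by the right ideal generated by the $\hbar\partial_j$, so $\cN=K_{\C^N}\hh$. Proposition \ref{prop:product} and the relative Poincar\'e lemma, applied to a local free resolution of $\cN_e$, show that the natural map
\begin{equation}\label{eq:poincare}
\mathrm{pr}^{-1}\Sp(\cN_e)[N]\longrightarrow\Sp(\cN_{e\times\id})
\end{equation}
on $L\times\C^N$ is a quasi-isomorphism. It intertwines $t$ with $t+N\hbar/2$.

\begin{prop}\label{prop:projection}
Let $e\colon L\to P$ be an immersion and $e'\colon L\to P'$ any holomorphic map. There is a natural quasi-isomorphism $\Sp(\cN_{(e,e')})\to\Sp(\cN_e)$. These maps are transitive and commute with $t$.
\end{prop}
\begin{proof}
Take a chart $\Lambda$ over $(e,e')$. Proposition \ref{prop:normalized}(3), applied to the module $\cO_{P'}\hh$ of order zero, gives $\sfV_{\Lambda^\flat}=\sfV_\Lambda/\sfV_\Lambda\widehat\eta'$ with the required order. We obtain a map of complete complexes
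\[\sfV_{\Lambda^\flat}\otimes^\bL_{\cB_P}\cD_P^\hbar\longrightarrow\sfV_\Lambda\otimes^\bL_{\cB_{P\times P'}}\big(\cD^\hbar_{P\times P'}/\cD^\hbar_{P\times P'}\partial_{p'}\big).\]
Modulo $\hbar$ it is the quasi-isomorphism between the Koszul complexes of $\eta$ on $\cO_{\Lambda^\flat}$ and of $(\eta,\eta')$ on $\cO_\Lambda$, tensored with $\C[\partial_p]$. So it is an isomorphism. Taking $\mathcal H^0$ shows that $\cN'_{\Lambda^\flat}\to\cN_\Lambda/\cN_\Lambda\partial_{p'}$ is surjective with torsion kernel.

The coherent $\cD_{P\times P'}$-module $\cN_\Lambda/\hbar$ is locally supported on the graph of a map $P\to P'$. By Kashiwara's equivalence the $\partial_{p'_j}$ form a regular sequence on it. Hence $\cN_\Lambda/\cN_\Lambda\partial_{p'}$ is torsion-free and equals $\cN_{\Lambda^\flat}$. The quotient map induces a map of Spencer complexes. It is a quasi-isomorphism modulo $\hbar$, and hence a quasi-isomorphism.

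Two choices of $\Lambda$ are related by some $g$ with coefficients independent of $p'$. On the quotients, $\Psi_g$ induces the transition map of $g|_{\partial_{p'}=0}$, by rigidity. So the local maps glue. Transitivity follows from rigidity and the transitivity of residues.
\end{proof}

By Remark \ref{rem:principle}, the complex $\Sp(\cN_e)$ is independent of $e$ up to a canonical isomorphism in the derived category.

\subsection{Globalization}
The space $L$ need not admit a global immersion into a manifold. A \defterm{thickening} of $L$ consists of a continuous map $\sigma\colon L\to\C^N$ with $N$ even, an open neighborhood $\widetilde L\subset L\times\C^N$ of its graph $\Gamma$, and an immersion $e\colon\widetilde L\to P$. Note that $\widetilde L\to S$ is an oriented d-Lagrangian.

\begin{lm}\label{lm:tube}
There is a thickening with $\sigma$ smooth, with $\widetilde L=\{(l,w)\mid|w-\sigma(l)|^2<\epsilon(l)\}$ for a positive smooth function $\epsilon$, and with $e$ a closed embedding into some $\C^d$.
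\end{lm}
\begin{proof}
Since $L$ has finite covering dimension, it has a finite cover by open sets with embeddings $e_a$ into $\C^m$. Each of these sets is a disjoint union of small neighborhoods. Choose a subordinate smooth partition of unity $\kappa_a$ and a proper smooth function $h$. Put $\sigma=(\kappa_a,\kappa_ae_a,h)\colon L\to\R^N$, adding a zero coordinate if needed to make $N$ even. This map is proper, and locally it extends to a smooth immersion of an ambient manifold.

Along $\Gamma$ the Levi form of $\rho=|w-\sigma|^2$ is $|dw-\partial\sigma|^2+|\partial\sigma|^2$. It is positive definite because $\sigma$ is a real immersion. Let $\epsilon<1$ be a locally finite sum of bump functions with small positive coefficients. If the coefficients are small enough, $\rho-\epsilon$ is strictly plurisubharmonic on $\widetilde L=\{\rho<\epsilon\}$. Then $|w|^2+(\epsilon-\rho)^{-1}$ is a strictly plurisubharmonic exhaustion, so $\widetilde L$ is Stein \cite{Narasimhan}. A Stein space of bounded embedding dimension is a closed subspace of some $\C^d$ \cite{Wiegmann}.
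\end{proof}

\begin{defn}
Choose a thickening and identify $\Gamma$ with $L$. We define
\[\sfM_L^\circ=\Sp(\cN_e)|_\Gamma[-N],\qquad\sfM_L=\sfM_L^\circ\loc.\]
The operator $t$ on these complexes is induced by $t+N\hbar/2$.
\end{defn}

This does not depend on the thickening. Given two of them, $\widetilde L_1\times_L\widetilde L_2$ is open in both $\widetilde L_1\times\C^{N_2}$ and $\widetilde L_2\times\C^{N_1}$. We apply \eqref{eq:poincare} and Proposition \ref{prop:projection}, and restrict to the graph of $(\sigma_1,\sigma_2)$. Triple products give the cocycle condition.

On an open subset of $L$ with an immersion $e$ we may take $N=0$. So locally $\sfM_L^\circ\cong\Sp(\cN_e)$, and in particular $\sfM^\circ_L$ is complete. For proper $i$, Remark \ref{rem:t} gives an action of $t$ on $\sfQ(L)$ near each point of a Darboux chart. This defines the $\hbar$-connection on the left side of Theorem \ref{main:comparison}.

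\section{Finiteness and duality}

In this section $i\colon L\to S$ is proper, and we put $\sfQ^\circ(L)=\rR i_*\sfM_L^\circ$. By properness $\sfQ(L)=\sfQ^\circ(L)\loc$.

\subsection{Elliptic pairs}
Let $\varpi\colon S\times P\to S$ be the projection. For a locally closed subset $B\subset P$, we write $\cG_B$ for the extension by zero of $\cG|_{S\times B}$. We need the following case of the finiteness, duality and K\"unneth theorems for good relative elliptic pairs.

\begin{thm}[Schapira--Schneiders \cite{SS}]\label{thm:SS}
Let $\cM$ be a coherent right $\cD_{S\times P/S}$-module generated by a coherent $\cO$-submodule. Let $B\subset P$ be a closed domain with smooth real analytic boundary. Suppose that $\operatorname{supp}\cM\cap(S\times B)$ is proper over $S$, and that the characteristic variety of $\cM$ in $S\times\T^*P$ contains no nonzero conormal vector of $\partial B$. Then:
\begin{enumerate}
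\item The complex $E=\rR\varpi_!(\Sp(\cM)_B)$ has $\cO_S$-coherent cohomology.
\item The natural map
\[\rR\varpi_!\big(\RcHom_{\cD_{S\times P/S}}(\cM,K_{S\times P/S})_{\Int B}\big)[\dim P]\longrightarrow\RcHom_{\cO_S}(E,\cO_S)\]
is an isomorphism.
\item For two such pairs, the natural map from the analytic external product of $E_1$ and $E_2$ to the complex associated with the external product of $\cM_1,\cM_2$ and with $B_1\times B_2$ is an isomorphism.
\end{enumerate}
\end{thm}

Fix a thickening as in Lemma \ref{lm:tube}, and regard $\cN=\cN_e$ as a sheaf on $S\times P$. We check the hypotheses of this theorem for $\cN/\hbar$, locally on $S$.

Let $\cR$ be the completed external product of $\cA_S$ and $(\cD_P^\hbar)^{\mathrm{op}}$. In a Darboux chart it is $\cD^{\mathrm{op}}_{S\times P/S}\hh$ with the star product in the variables of $S$. Taylor expansion in $\eta$ maps $\cA_{S\times\overline{\T^*P}}|_{S\times P}$ to $\cR$. For a chart $\Lambda$ the natural map
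\begin{equation}\label{eq:relative}
\sfV_\Lambda\otimes^\bL_\cB\cD_P^\hbar\longrightarrow\cR\otimes^\bL_{\cA_{S\times\overline{\T^*P}}}\sfV_\Lambda
\end{equation}
is an isomorphism. Indeed, both sides are complete, and both reduce to the Koszul complex of $\eta$ on $\cO_\Lambda$ tensored with $\C[\partial_p]$. The formula for $\Psi_g$ makes sense on the right side and is $\cR$-linear. So $\cN$ is a coherent $\cR$-module. The image of $\sfV_\Lambda$ in $\cN/\hbar$ is a generating coherent $\cO$-submodule. It does not depend on $\Lambda$, since $g\equiv1$ modulo $\hbar$.

Two embeddings of an analytic germ into manifolds of the same dimension differ by a local isomorphism. So locally $e$ has the form $e_0\times\id\colon L\times\C^N\to P_0\times\C^N$. By Proposition \ref{prop:product}, the characteristic covectors of $\cN/\hbar$ vanish on the fibers of $\mathrm{pr}\colon\widetilde L\to L$. By \eqref{eq:poincare}, $\Sp(\cN)$ is locally a pullback from $L$.

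Extend $\rho=|w-\sigma|^2$ smoothly to $P$. Take a relatively compact open subset $S'\subset S$, and $c>0$ with $3c<\epsilon$ over its closure. By Whitney's approximation theorem there is a real analytic function $\varphi$ on $P$ which is uniformly $C^2$-close to $\rho$. After a small change of $c$ we may assume that $c$ is a regular value of $\varphi$. Put $B=\{\varphi\le c\}$.

For $l\in i^{-1}(S')$ the set $B\cap\mathrm{pr}^{-1}(l)$ lies in the ball $\{\rho\le2c\}$, on which $\varphi$ is strictly convex. So it is a compact convex set containing $\sigma(l)$ in its interior, and the fiberwise differential of $\varphi$ is nonzero on its boundary. Thus $(\cN/\hbar,B)$ satisfies the hypotheses of Theorem \ref{thm:SS} over $S'$.

Convexity and proper base change also give the following. If a bounded complex $\cG$ on $\widetilde L$ is locally a pullback from $L$, then over $S'$ the natural maps
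\begin{equation}\label{eq:convex}
\rR\varpi_!\cG_B\longrightarrow\rR i_*(\cG|_\Gamma),\qquad
\rR i_*(\cG|_\Gamma)[-2N]\cong\rR\varpi_!\rR\Gamma_\Gamma\cG\longrightarrow\rR\varpi_!\cG_{\Int B}
\end{equation}
are isomorphisms. Here $\rR\Gamma_\Gamma$ denotes sections with support in the graph.

\subsection{Finiteness and the K\"unneth formula}

\begin{prop}\label{prop:finiteness}
The complex $\sfQ^\circ(L)$ is bounded and coherent, and $\sfQ(L)$ has holonomic cohomology. For two proper oriented d-Lagrangians, the natural map $\sfQ(L)\ubox^\bL\sfQ(M)\to\sfQ(L\times M)$ is an isomorphism.
\end{prop}
\begin{proof}
The complex $\sfQ^\circ(L)$ is bounded and complete. Its reduction is coherent by \eqref{eq:convex} and Theorem \ref{thm:SS}(1). Hence it is coherent. Its support lies in the analytic set $i(L)$. Since $\beta$ vanishes on every submanifold of $L^\red$, so does $i^*\omega=d\beta$. Thus $i(L)$ is isotropic and the cohomology of $\sfQ(L)$ is holonomic.

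Use the product thickening for $L\times M$. Proposition \ref{prop:product} gives a map $\sfQ^\circ(L)\ubox^\bL\sfQ^\circ(M)\to\sfQ^\circ(L\times M)$ of complete complexes. The first isomorphism in \eqref{eq:convex} also holds for a product of two domains $B$. So locally the reduction of our map is the isomorphism of Theorem \ref{thm:SS}(3).
\end{proof}

\subsection{Duality}

\begin{prop}\label{prop:duality}
There is an isomorphism $\sfQ(\overline L)\cong\RcHom_{\W_S}(\sfQ(L),\W_S)[n]$.
\end{prop}
\begin{proof}
Let $\overline\cN$ be the module attached to the same thickening of $\overline L$. Combine \eqref{eq:local}, \eqref{eq:relative} and Proposition \ref{prop:normalized}(4), and pass from left to right $\cD_P$-modules by transposition. In each chart this gives
\begin{equation}\label{eq:Ndual}
\RcHom_\cR(\cN,\cR)\loc\otimes_{\cO_P}K_P\cong\overline\cN\loc[-n-d].
\end{equation}
The map $\Psi_g$ is transport of structure along $\Phi_g$, followed by multiplication by $g^{-1}$. The duality of normalized modules commutes with QSTs. So the inverse dual of $\Psi_g$ is the transition map of $\overline\cN$ given by the inverse transpose of $g$, which again lies in $G$. Both sides of \eqref{eq:Ndual} lie in a single degree, so the local isomorphisms glue.

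Let $\cK$ be the completed external product of $\cA_S$ and $K_P\hh$. It is an $\cR$-module with a commuting right action of $\cA_S$. The relative Poincar\'e lemma gives $\Sp(\cK)[d]\cong\varpi^{-1}\cA_S[2d]=\varpi^!\cA_S$. Put $\Sol=\RcHom_\cR(\cN,\cK)[d]$. By \eqref{eq:Ndual} and the Koszul resolution of $\cK$,
\[\Sol\loc\cong\Sp(\overline\cN)\loc[-n].\]
In particular $\Sol\loc$ is locally a pullback from $L$.

Applying $\Sp$ to homomorphisms gives a map $\Sol\to\RcHom_{\varpi^{-1}\cA_S}(\Sp(\cN),\varpi^!\cA_S)$. Invert $\hbar$, take sections with support in $\Gamma$ and apply Verdier duality. This gives a globally defined map
\[\sfQ(\overline L)[-n-N]\longrightarrow\RcHom_{\W_S}(\sfQ(L)[N],\W_S).\]
By \eqref{eq:convex}, over $S'$ it is obtained by inverting $\hbar$ in
\[\rR\varpi_!\Sol_{\Int B}\longrightarrow\RcHom_{\cA_S}(\rR\varpi_!\Sp(\cN)_B,\cA_S).\]
The target is coherent. The source is complete. Indeed, the local product form of $\cN$ and the Poincar\'e lemma show that $\Sol$ itself is locally the pullback of a complete complex on $L$, so \eqref{eq:convex} applies to it. Modulo $\hbar$ the map is the isomorphism of Theorem \ref{thm:SS}(2). Hence it is an isomorphism.
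\end{proof}

\section{Composition and the DT sheaf}

In this section we finish the proofs of the two main theorems.

\subsection{Vanishing cycles}\label{sect:DT}
We recall what we need about the DT sheaf. For a function $f$ on a manifold $U$ which vanishes on its reduced critical locus, put
\[\DR_f=(\Omega_U^\bullet\hp,d+\hbar^{-1}df)[\dim U],\]
with the connection $\hbar\partial_\hbar-\hbar^{-1}f$. By \cite[Theorems 5.7 and 5.9, Proposition 5.15]{GS} there is an isomorphism
\begin{equation}\label{eq:localGS}
\DR_f\cong\RH^{-1}(\phi_f,T)
\end{equation}
of perverse sheaves with $\hbar$-connection. It is natural under isomorphisms of $(U,f)$, and it takes the exterior product of forms to the Thom--Sebastiani isomorphism.

Let $X$ be an oriented d-critical locus. On a critical chart $(U,f)$ of even dimension, $(\phi_X,T_X)$ is $(\phi_f,T)\otimes_{\Z/2}Q_U$. Here $Q_U$ is the torsor of isomorphisms between the orientation and $K_U$, as square roots of $K_U^{\otimes2}$. Any two critical charts embed locally in a third, and every embedding is locally a stabilization \cite[Theorem 2.20 and Proposition 2.22]{Joyce}. So the gluing of even-dimensional charts is generated by isomorphisms of charts and by the move
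\begin{equation}\label{eq:stabilization}
(U,f)\rightsquigarrow(U\times\C^2,f+q),\qquad q=\tfrac12(z_1^2+z_2^2).
\end{equation}
For this move the canonical bundles are compared using $dz_1\wedge dz_2$. The sheaves are compared using the Thom--Sebastiani isomorphism and a fixed generator of $\phi_q$; see \cite{BBDJS} and \cite[Section 6.4]{GS}. Multiplying either comparison by a universal constant $c$ gives an isomorphic result, by rescaling with $c^{\dim U/2}$ on each chart.

\subsection{Proof of Theorem \ref{main:quant}}
Part (3) is contained in Propositions \ref{prop:finiteness} and \ref{prop:duality}. We prove the other parts in turn.

\textbf{Step 1}. Suppose $L$ is a submanifold. Then every chart is transverse to $S\times P$. By Proposition \ref{prop:normalized}(3), $\sfV_\Lambda\otimes^\bL_\cB\cO_P\hh$ is normalized along $L$ of order $-n/4$. By \eqref{eq:local} its localization is $\sfM_L$. The transition maps $m\otimes h\mapsto\gamma(m)\otimes g^{-1}h$ preserve these lattices, their symbols and $t$. So do the maps of Proposition \ref{prop:projection}. By rigidity $\sfM_L\cong\sfV_L\loc$. This proves (1).

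\textbf{Step 2}. Suppose $S$ is a point, so that $L$ is a d-critical locus by Remark \ref{rem:dcrit}. A critical chart $(U,f)$ of even dimension gives the chart $\Lambda=\{\eta=-df\}$. For it $K_e=K_U^{\otimes2}$ and
\[\sfV_\Lambda=K_U\hh e^{f/\hbar}\otimes_{\Z/2}Q_U,\qquad t=\hbar^2\partial_\hbar-f-\tfrac12\hbar\dim U.\]
By \eqref{eq:local}, multiplication by $\hbar^{-\dim U/2}$ identifies $\sfM_L$ with $\DR_f\otimes_{\Z/2}Q_U$, compatibly with the connections. In particular $\sfM_L$ is perverse, so it remains to compare the gluing maps.

By Remark \ref{rem:principle}, an isomorphism of charts acts by pullback of forms, and the move \eqref{eq:stabilization} acts through the projection $U\times\C^2\to U$. Let $\Lambda'$ be the chart of $f+q$. On it $\zeta=-z$, so the residue sends $(\alpha\wedge dz_1\wedge dz_2)^{\otimes2}$ to $\alpha^{\otimes2}$. Thus $K_L^\vir$ is Joyce's virtual canonical bundle. Now consider
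\[\sfV_\Lambda\longrightarrow\sfV_{\Lambda'}/\sfV_{\Lambda'}\widehat\zeta,\qquad\alpha\mapsto[\alpha\wedge dz_1\wedge dz_2].\]
This map preserves symbols. The identity $(\hbar\partial_{z_j}+z_j)z_j=\hbar+z_j^2$ shows that $(q+\hbar)\,\alpha\wedge dz_1\wedge dz_2$ vanishes in the quotient. So the map also commutes with $t$. By rigidity it is the identification used in Proposition \ref{prop:projection}.

Hence, up to a universal sign, the gluing map $\DR_f\to\DR_{f+q}$ is the exterior product with the horizontal class $\hbar^{-1}dz_1\wedge dz_2$. Under \eqref{eq:localGS} this class is a fixed generator of $\phi_q$. So the gluing maps are those of Section \ref{sect:DT}. Morphisms of perverse sheaves glue, which proves (2).

\textbf{Step 3}. Let $L$ and $M$ be as in (4), with $\dim S_j=2n_j$. Write $\Delta(-)$ for the derived tensor product with $\cC_{S_2}$ over $\cA_{\overline S_2\times S_2}$. By definition
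\[\sfQ(L)\uten^\bL_{\W_{S_2}}\sfQ(M)=\Delta\big(\sfQ(L)\ubox^\bL\sfQ(M)\big).\]
The module $\cC_{S_2}$ locally has a finite free resolution. So Proposition \ref{prop:finiteness} and the projection formula identify this complex with $\rR k_*\Delta(\sfM_{L\times M})$. It remains to prove that $\Delta(\sfM_{L\times M})\cong\sfM_{L\circ M}$.

Choose thickenings $e_1\colon\widetilde L\to P_1$ and $e_2\colon\widetilde M\to P_2$. The restriction $e$ of $e_1\times e_2$ to $\widetilde L\circ\widetilde M$ is a thickening of $L\circ M$. Put $d=\dim(P_1\times P_2)$. Any two charts $\Lambda_1,\Lambda_2$ compose transversally. By Proposition \ref{prop:normalized}(3) and Example \ref{ex:diagonal}, $\Delta(\sfV_{\Lambda_1\times\Lambda_2})$ is normalized along $\Lambda_1\circ\Lambda_2$ for the orientation of Section \ref{sect:orientation}. Its order is
\[\Big(-\frac{n_1+2n_2+n_3}4-\frac d2\Big)-\frac{n_2}2+n_2=-\frac{n_1+n_3}4-\frac d2.\]
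So it is canonically $\sfV_{\Lambda_1\circ\Lambda_2}$. The functor $\Delta$ commutes with tensoring over $\cB$. Hence \eqref{eq:local} gives local isomorphisms
\begin{equation}\label{eq:reduction}
\Delta(\cN_{e_1\times e_2})\loc\cong\cN_e\loc
\end{equation}
of complexes concentrated in degree zero.

A change of $\Lambda_1$ and $\Lambda_2$ is given by $g=g_1g_2$ with $g_j\in\cD_{P_j}^\hbar$. The same $g$ relates the composite charts. The corresponding map $\gamma$ is linear over $\cA_{\overline S_2\times S_2}$, and by rigidity $\Delta(\gamma)$ is the map $\gamma$ of the composite charts. So the isomorphisms \eqref{eq:reduction} commute with $\Psi_g$, and they glue. Taking Spencer complexes and restricting to the graph proves (4). All the maps used in this step commute with $t$. \qed

\subsection{Proof of Theorem \ref{main:comparison}}
The space $X=\overline L\circ M$ is an oriented d-Lagrangian in a point, that is, an oriented d-critical locus. When $S_1$ and $S_3$ are points, $\uten^\bL$ is the usual derived tensor product. So parts (4) and (2) of Theorem \ref{main:quant} give
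\[\sfQ(\overline L)\otimes^\bL_{\W_S}\sfQ(M)\cong\rR\pi_*\sfM_X\cong\rR\pi_*\RH^{-1}(\phi_X,T_X).\]

Near $s\in S$ normalize $t$ on both factors as in Remark \ref{rem:t}. The sum of the two functions $f$ is locally constant on $X^\red$ and vanishes on $\pi^{-1}(s)$, so it vanishes near that fiber. Thus $t\otimes1+1\otimes t$ corresponds to the normalized operator $t$ on $\sfM_X$, and the connections agree.

Finally, $\sfQ(L)$ is a perfect complex. So part (3) identifies $\RcHom_{\W_S}(\sfQ(L),\sfQ(M))[n]$ with the tensor product above. \qed

\begin{thebibliography}{BBDJS}

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015), 85--151.

\bibitem[DS]{DS} A. D'Agnolo and P. Schapira, \emph{Quantization of complex Lagrangian submanifolds}, Adv. Math. 213 (2007), 358--379.

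\bibitem[Gr]{Grauert} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958), 460--472.

\bibitem[GS1]{GS} S. Gunningham and P. Safronov, \emph{Deformation quantization and perverse sheaves}, arXiv:2312.07595.

\bibitem[GS2]{GS2} S. Gunningham and P. Safronov, \emph{Skein modules via perverse sheaves}, arXiv:2612.40928.

\bibitem[H]{Hormander} L. H\"ormander, \emph{Fourier integral operators I}, Acta Math. 127 (1971), 79--183.

\bibitem[J]{Joyce} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. 101 (2015), 289--367.

\bibitem[JS]{JS} D. Joyce and P. Safronov, \emph{A Lagrangian neighbourhood theorem for shifted symplectic derived schemes}, Ann. Fac. Sci. Toulouse Math. 28 (2019), 831--908.

\bibitem[KKPS]{KKPS} A. Khan, T. Kinjo, H. Park and P. Safronov, \emph{Perverse pullbacks}, arXiv:2510.16563.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Deformation quantization modules}, Ast\'erisque 345 (2012).

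\bibitem[LNS]{LNS} W. Li, D. Nadler and V. Shende, \emph{Microsheaf composition of Lagrangian correspondences}, arXiv:2511.19814.

\bibitem[M]{Mladenov} B. Mladenov, \emph{Differential graded categories in holomorphic symplectic geometry}, arXiv:2604.06630.

\bibitem[N]{Narasimhan} R. Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. 146 (1962), 195--216.

\bibitem[Pr]{Pridham} J. P. Pridham, \emph{Quantisation of derived Lagrangians}, Geom. Topol. 26 (2022), arXiv:1607.01000.

\bibitem[PS]{PS} P. Polesello and P. Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004), no. 49, 2637--2664.

\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013), 271--328.

\bibitem[SaS]{SabbahSaito} C. Sabbah and M. Saito, \emph{Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems}, Algebr. Geom. 1 (2014), 107--130.

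\bibitem[ScS]{SS} P. Schapira and J.-P. Schneiders, \emph{Elliptic pairs I. Relative finiteness and duality}, Ast\'erisque 224 (1994), 5--60.

\bibitem[W]{Wiegmann} K.-W. Wiegmann, \emph{Einbettungen komplexer R\"aume in Zahlenr\"aume}, Invent. Math. 1 (1966), 229--242.

\end{thebibliography}

\end{document}
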